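\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\hnu}{\widehat{\nu}}

\title[KLS for higher-order Poincar\'e constants]{The Kannan--Lov\'asz--Simonovits theorem for higher-order Poincar\'e constants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35P15, 52A23, 53C23, 60E15}
\keywords{Poincar\'e constant; Log-concave measure; Neumann eigenvalue; Convex partition; Multi-way isoperimetric constant}

\begin{document}

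\begin{abstract}
We extend the Kannan--Lov\'asz--Simonovits theorem from the spectral gap to the higher eigenvalues, with a constant that depends neither on the dimension nor on the index. Every log-concave probability measure on $\R^n$ has a marginal of dimension at most $e^{Ck^2}$ whose first $k$ eigenvalues agree with its own up to a universal factor. The same holds for the higher-order $p$-Poincar\'e constants, $1<p<\infty$, with a factor depending only on $p$. We also bound these constants from both sides by the covariance and the moments of linear functionals. As an application, we determine the bottom of the essential spectrum of an infinite-dimensional log-concave measure up to a universal factor, and we characterize discreteness of the spectrum. The main tool is a partition into convex cells, almost all of small covariance, whose number does not depend on $n$.
\end{abstract}

\maketitle

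%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $m=e^{-f}dx$ be a log-concave probability measure on $\R^n$, so that $f:\R^n\to(-\infty,\infty]$ is convex. The basic example is the normalized volume of a convex body. For $k\geq1$ and $p\in[1,\infty)$ we study the \textit{$k$-th $p$-Poincar\'e constant}
\begin{equation}\label{eq:def}
\hnu_{k,p}(m):=\inf_{L}\sup_{\phi\in L\setminus\{0\}}\frac{\int|\nabla\phi|^p\,dm}{\int|\phi|^p\,dm},
\end{equation}
where $L$ ranges over the $(k+1)$-dimensional subspaces of $L^p(m)$ consisting of Lipschitz functions. This is the modified constant of Funano--Sakurai \cite{FS}. It is within a factor $2^p$ of their constant $\nu_{k,p}$ (Proposition 2.2 in \cite{FS}). We put $\lambda_k(m):=\hnu_{k,2}(m)$. This is the $k$-th nontrivial min-max value of the weighted Laplacian, and for a convex body it is the $k$-th nontrivial Neumann eigenvalue.

Dimension-free upper bounds for (\ref{eq:def}), such as those in \cite{CGY,FS}, come from explicit test functions. Our aim is a converse: simple test functions always suffice, however large $n$ is. For $k=1$ this is the content of the Kannan--Lov\'asz--Simonovits (KLS) conjecture \cite{KLS}, according to which linear functions attain $\lambda_1$ up to a universal factor. The conjecture was recently proved by Bizeul--Klartag--Lehec \cite{BKL}, building on Song--Zhang \cite{SZ} (see also \cite{BK}). We use their theorem throughout, and we do not give a new proof of it.

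The letters $C,c$ denote positive universal constants that may change from line to line. We write $a\lesssim b$ for $a\leq Cb$, and $a\simeq b$ for $a\lesssim b\lesssim a$.

\subsection{Reduction to bounded dimension}
For a subspace $E\subset\R^n$, let $P_E$ be the orthogonal projection onto $E$ and let $m_E$ be the image of $m$ under $P_E$. Functions on $E$ are admissible in (\ref{eq:def}), so $\hnu_{k,p}(m)\leq\hnu_{k,p}(m_E)$. The KLS theorem says that, for $k=1$, some line $E$ reverses this inequality up to a universal factor. Our first main result is the following.

\begin{thm}\label{thm:marginal}
Let $m$ be a log-concave probability measure on $\R^n$, and let $k\geq1$. There is a subspace $E\subset\R^n$ with $\dim E\leq e^{Ck^2}$ such that
\begin{equation}\label{eq:marginal}
\lambda_j(m)\leq\lambda_j(m_E)\leq C\,\lambda_j(m)\qquad(j=1,\dots,k).
\end{equation}
More generally, for each $p\in(1,\infty)$ there is a subspace $E$ with $\dim E\leq e^{Ck^2}$ such that $\hnu_{j,p}(m_E)\leq C_p\,\hnu_{j,p}(m)$ for $j=1,\dots,k$, where $C_p$ depends only on $p$.
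\end{thm}

\begin{rem}
The factor in (\ref{eq:marginal}) is independent of both $n$ and $k$. The earlier estimates known to us lose a factor in one of them. Liu \cite{Liu} proved $\lambda_k\lesssim k^2\lambda_1$, improving on Funano--Shioya \cite{FSh} and Funano \cite{F0}. Together with the KLS theorem, this gives a line $E$ with $\lambda_k(m_E)\lesssim k^2\lambda_k(m)$. On the other hand, Funano's domain monotonicity theorem \cite{F2} compares all Neumann eigenvalues of a convex body with those of a box, at the cost of a power of $n$ (see \cite{F3}).

We do not claim that the bound $e^{Ck^2}$ is optimal. In Section \ref{sec:sharp} we show that $\dim E$ has to grow at least like a power of $k$.
\end{rem}

\subsection{Bounds by covariance and moments}
Let $X$ be a random vector with law $m$. Let $\sigma_1(m)^2\geq\dots\geq\sigma_n(m)^2$ be the eigenvalues of its covariance matrix, and put $\sigma_j(m):=0$ for $j>n$. Define
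\[
\omega_k(m):=\frac1k\sup_{|u|=1}\bigl(\E|\langle u,X-\E X\rangle|^k\bigr)^{1/k},\qquad
\beta_k(m):=\max\{\sigma_k(m),\omega_k(m)\}.
\]
The number $\sigma_k$ is large when $m$ has $k$ long directions. The number $\omega_k$ is large when one direction is long enough to carry $k$ slow oscillations. We show that these are the only reasons for having very many small eigenvalues.

For a Borel set $A$ with open $r$-neighborhood $U_r(A)$, put
\[
m^+(A):=\liminf_{r\to0}\frac{m(U_r(A)\setminus A)}{r}.
\]
The \textit{multi-way isoperimetric constant} $\mathcal I_k(m)$ is the infimum of $\max_\alpha m^+(A_\alpha)/m(A_\alpha)$ over all disjoint Borel sets $A_0,\dots,A_k$ of positive measure.

\begin{thm}\label{thm:explicit}
There are integers $N_k\leq e^{Ck^2}$ such that, for every log-concave probability measure $m$ on $\R^n$ and all $k\geq 1$ and $p\in[1,\infty)$,
\begin{equation}\label{eq:explicit}
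\hnu_{k,p}(m)^{\frac1p}\lesssim\frac1{\beta_k(m)}\lesssim\min\bigl\{p\,\hnu_{N_k,p}(m)^{\frac1p},\ \mathcal I_{N_k}(m)\bigr\}.
\end{equation}
In particular, $\lambda_k(m)\lesssim\beta_k(m)^{-2}\lesssim\lambda_{N_k}(m)$.
\end{thm}

Note that $\beta_1=\sigma_1$, and that the KLS theorem reads $\lambda_1\simeq\beta_1^{-2}$. The shift of index in (\ref{eq:explicit}) cannot be avoided: $N_k$ must grow at least exponentially (see Section \ref{sec:sharp}). The shift disappears in the limit $k\to\infty$, which leads to a formula in infinite dimensions.

Let $m$ be a probability measure on $\R^{\mathbb N}$ whose marginal $m_n$ on the first $n$ coordinates has a log-concave density for every $n$. Then $\lambda_k(m):=\inf_n\lambda_k(m_n)$ is the $k$-th min-max value of the $\ell^2$-Dirichlet form on cylinder functions. When this form is closable, $\lim_k\lambda_k(m)$ is the bottom of its essential spectrum. Put $\beta_k(m):=\sup_n\beta_k(m_n)$.

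\begin{cor}\label{cor:infinite}
In this setting,
\[
\lim_{k\to\infty}\lambda_k(m)\simeq\sup_k\beta_k(m)^{-2}.
\]
Moreover, $\lambda_k(m)\to\infty$ if and only if the covariance of $m$ is a compact operator on $\ell^2$ and
\begin{equation}\label{eq:expmoments}
\sup_{u}\E\,e^{t|\langle u,X-\E X\rangle|}<\infty\quad\text{for every }t>0,
\end{equation}
where $u$ runs over the finitely supported unit vectors.
\end{cor}

\subsection{Convex partitions}
Both theorems rest on a higher-order form of the KLS isoperimetric inequality. By a \textit{convex partition} we mean a finite partition of $\R^n$ into convex cells of positive measure, obtained by repeatedly cutting one cell by a hyperplane.

\begin{thm}\label{thm:cheeger}
Let $m$ be a log-concave probability measure on $\R^n$, and let $k\geq1$. There is a convex partition $\mathcal P$ with at most $e^{Ck^2}$ cells such that every Borel set $A$ satisfies
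\begin{equation}\label{eq:cheeger}
\sum_{K\in\mathcal P}\min\{m(K\cap A),\,m(K\setminus A)\}\leq C\,\beta_k(m)\,m^+(A).
\end{equation}
\end{thm}

Thus every set of small perimeter is close to a union of cells of one fixed partition.

Let us describe the difficulty in the proof. One would like to cut $m$ along its long principal axes and apply the KLS theorem to each cell. But cutting can create new long axes. Consider the product of $d$ copies of the density $\frac12e^{-x}$ on $\{|y|\leq x\}\subset\R^2$, and stretch the $x$-coordinates. Every $y_i$ has bounded variance. Yet conditionally on $(x_1,\dots,x_d)$, the largest variance of a $y_i$ is typically of order $\log^2d$. So the cuts have to be chosen adaptively, and we must show that the process stops after a number of steps that does not depend on $n$. We combine three principles:
\begin{enumerate}
\item a cell with two long axes can be bisected so that a certain function of the covariance matrix decreases on \emph{both} halves (Lemma \ref{lem:bisect});
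\item if a cell has at most one long axis, then half of its mass can be sliced into slabs with no long axis (Lemma \ref{lem:slice});
\item the part that remains after $O(k)$ rounds of (1) and (2) is too small to contain a bottleneck (Lemma \ref{lem:small}).
\end{enumerate}

\begin{rem}
Bisection by the ham sandwich argument goes back to Payne--Weinberger \cite{PW}, and it underlies the localization method of \cite{KLS}. Lower bounds for higher eigenvalues by partitions are due to Buser and Gromov, and were developed for convex domains by Funano \cite{F1} (see also Proposition 6.1 in \cite{FS}). Controlling a decomposition through a function of the covariance matrix is an idea from Eldan's stochastic localization \cite{E1,E2}. Principle (3) is a special case of E.~Milman's passage from concentration to isoperimetry \cite{Mi2}. The Gaussian smoothing in Section \ref{sec:marginal} is in the spirit of Ledoux \cite{Le} and Klartag--Putterman \cite{KP}. The new ingredient is principle (1), and with it the bound on the number of cells in Theorem \ref{thm:partition}.
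\end{rem}

\subsection{Organization}
Section \ref{sec:prelim} lists the known results that we use. In Section \ref{sec:partition} we construct the convex partitions. Section \ref{sec:bounds} contains the proofs of Theorems \ref{thm:cheeger} and \ref{thm:explicit}, and Section \ref{sec:marginal} that of Theorem \ref{thm:marginal}. Section \ref{sec:sharp} concerns sharpness. In Section \ref{sec:infinite} we prove Corollary \ref{cor:infinite} and a compactness criterion for Lipschitz functions.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|_p$ for $L^p$-norms and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm.

\subsection{The KLS theorem}
The following is Theorem 1.1 in \cite{BKL}, together with its standard equivalent forms (see \cite{Le,Mi1}).

\begin{thm}[\cite{BKL}]\label{thm:KLS}
Let $m$ be a log-concave probability measure on $\R^n$, and put $\sigma:=\sigma_1(m)$. For every locally Lipschitz $\phi\in L^2(m)$, every Borel set $A$, every $1$-Lipschitz function $h$ and every $q\geq1$,
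\begin{align}
\Var_m(\phi)&\lesssim\sigma^2\int|\nabla\phi|^2\,dm,\label{eq:KLS1}\\
\min\{m(A),1-m(A)\}&\lesssim\sigma\,m^+(A),\label{eq:KLS2}\\
\Bigl\|h-\int h\,dm\Bigr\|_q&\lesssim\sigma q.\label{eq:KLS3}
\end{align}
\end{thm}

\subsection{Log-concave measures}
Log-concavity is preserved by taking marginals, by convolution, and by restriction to convex sets. We also use the following classical facts (see \cite{BGVV,LV}).

Let $W$ be a real log-concave random variable with variance $\sigma^2$. Its density is at most $1/\sigma$, and hence
\begin{equation}\label{eq:L1L2}
\E|W-a|\geq\sigma/4\qquad(a\in\R).
\end{equation}
The density is at least $c/\sigma$ between the first and third quartiles. Its value at $\E W$ is at least $1/e$ times its supremum. Among sets of given measure on the line, a half-line has the least boundary measure (Bobkov \cite{B}).

A log-concave density on $\R^2$ with mean zero and identity covariance is at most $Ce^{-c|x|}$. Finally, a probability measure proportional to $e^{-|x-y|^2/2}\,dm(x)$, with $m$ log-concave, has covariance at most $I$ (Brascamp--Lieb \cite{BL}).

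\subsection{Boundary measures and needles}
For a bounded Lipschitz function $\psi$ we have the co-area inequality (see \cite{BH})
\begin{equation}\label{eq:coarea}
\int_{\R}m^+(\{\psi>t\})\,dt\leq\int|\nabla\psi|\,dm.
\end{equation}
By truncation it extends to locally Lipschitz functions. If $m=\int m_\alpha\,d\pi(\alpha)$ and $m_\alpha^+(A)\geq F(\alpha)$ for a measurable $F\geq0$, then Fatou's lemma gives
\begin{equation}\label{eq:fatou}
m^+(A)\geq\int F\,d\pi.
\end{equation}

\begin{thm}[Klartag \cite{K}]\label{thm:needle}
Let $m$ be a log-concave probability measure on $\R^n$, and let $A$ be a Borel set with $0<m(A)<1$. There are a $1$-Lipschitz function $h$ and a decomposition $m=\int m_\alpha\,d\pi(\alpha)$, with $\pi$ a probability measure, that have the following properties. Each $m_\alpha$ is a probability measure with a log-concave density on an interval of a line, $h$ is an arclength parameter on this interval, and $m_\alpha(A)=m(A)$.
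\end{thm}

For $n\geq2$ this is Theorems 1.2 and 1.5(C) in \cite{K}, applied to Lebesgue measure and the function $(1_A-m(A))e^{-f}$. One multiplies each needle by $e^{-f}$ and normalizes it. Needles that reduce to a point carry no $m$-mass, because $1_A-m(A)$ never vanishes. For $n=1$ there is nothing to prove.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Partitions into cells of small covariance}\label{sec:partition}

In this section $m$ is a log-concave probability measure on $\R^n$. For a convex set $K$ with $m(K)>0$, let $m_K$ be the normalized restriction of $m$ to $K$. Let $\Sigma_K$ be its covariance matrix, and put $\sigma_j(K):=\sigma_j(m_K)$. We write $\log_+t:=\log\max\{t,1\}$. Our goal is the following statement.

\begin{thm}\label{thm:partition}
Let $r>0$ and let $D\geq1$ be an integer. There is a convex partition with at most
\[
\exp\Bigl(CD^2+C\sum_j\log_+\frac{\sigma_j(m)}{r}\Bigr)
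\]
cells such that the cells $K$ with $\sigma_1(K)>Cr$ have total measure at most $2^{-D}$.
\end{thm}

\subsection{A potential}
Let $M\geq2$ be a universal constant, to be fixed in Lemma \ref{lem:bisect}. For $t>0$ define
\[
\tau(t):=\min\{\max\{t,1\},M\}-1,\qquad g(t):=\int_0^t\frac{\tau(s)}{s}\,ds,
\]
and set
\[
\Psi(K):=\Tr g(\Sigma_K)\geq0.
\]
Since $g$ vanishes on $(0,1]$, the short axes of $K$ do not contribute to $\Psi(K)$. From the definition we have
\begin{equation}\label{eq:g}
\log_+(t/M)\leq g(t)\leq M\log_+t,\qquad\tau(t)^2\leq2Mg(t).
\end{equation}
The derivative of $g(t)+\log t$ equals $1/t$, $1$ and $M/t$ on $(0,1]$, $[1,M]$ and $[M,\infty)$, respectively. Hence $g+\log$ is concave and of class $C^1$.

\begin{lem}\label{lem:step}
There is a universal constant $C_0$, independent of $M$, with the following property. If $K'\subset K$ are convex and $m(K')\geq m(K)/4>0$, then
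\begin{equation}\label{eq:step}
\Psi(K')\leq\Psi(K)+\Tr\bigl(g'(\Sigma_K)(\Sigma_{K'}-\Sigma_K)\bigr)+C_0.
\end{equation}
Moreover, for a constant $C_1\geq1$ depending only on $M$,
\begin{equation}\label{eq:growth}
\sqrt{\Psi(K')}\leq\sqrt{\Psi(K)}+C_1.
\end{equation}
\end{lem}

\begin{proof}
Let $X$ have law $m_K$, put $V:=\Sigma_K^{-1/2}(X-\E X)$, and let $S$ be the event $\{X\in K'\}$. The covariance of $V$ conditioned on $S$ is
\[
B:=\Sigma_K^{-1/2}\Sigma_{K'}\Sigma_K^{-1/2}.
\]
Since $\Prob(S)\geq1/4$, every square-integrable random variable $F$ satisfies $|\E[F\mid S]-\E F|\leq2\sqrt{\Var F}$. Linear functions of $V$ give $|\E[V\mid S]|\leq2$. For a symmetric matrix $T$, (\ref{eq:KLS1}) gives $\Var\langle TV,V\rangle\lesssim\|T\|_{\HS}^2$. It follows that
\begin{equation}\label{eq:HS}
\|B-I\|_{\HS}\leq C.
\end{equation}
For a unit vector $u$, the density of $\langle u,V\rangle$ is at most $1$. Its density conditioned on $S$ is therefore at most $4$, and so $B\geq cI$. For $t\geq c$ we have $t-1-\log t\lesssim(t-1)^2$. Thus (\ref{eq:HS}) yields
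\begin{equation}\label{eq:logdet}
\Tr(B-I)-\log\det B\leq C_0.
\end{equation}

The trace of a concave function of a symmetric matrix is concave, so it lies below its tangent. For the function $g+\log$ at $\Sigma_K$, this reads
\[
\Psi(K')+\log\det B\leq\Psi(K)+\Tr\bigl(g'(\Sigma_K)(\Sigma_{K'}-\Sigma_K)\bigr)+\Tr(B-I).
\]
With (\ref{eq:logdet}) we obtain (\ref{eq:step}).

Since $tg'(t)=\tau(t)$, the trace in (\ref{eq:step}) equals $\Tr(\tau(\Sigma_K)(B-I))$. By (\ref{eq:g}) and (\ref{eq:HS}), it is at most $C\sqrt{2M\Psi(K)}$. This gives (\ref{eq:growth}).
\end{proof}

\subsection{Bisecting and slicing}
From now on $M:=16(C_0+1)+1$.

\begin{lem}\label{lem:bisect}
If $\sigma_2(K)^2\geq M$, then some hyperplane cuts $K$ into two parts $K^+$ and $K^-$ of equal measure with
\[
\Psi(K^\pm)\leq\Psi(K)-1.
\]
\end{lem}

\begin{proof}
Let $X$ have law $m_K$ and write $\Sigma:=\Sigma_K$. Let $F$ be the plane spanned by two top eigenvectors of $\Sigma$. For a unit vector $u\in F$, cut $K$ at the median $a_u$ of $\langle u,X\rangle$, and let $K^+$ be the upper part. The median is unique and depends continuously on $u$. Hence
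\[
u\longmapsto\Tr\bigl(g'(\Sigma)(\Sigma_{K^+}-\Sigma_{K^-})\bigr)
\]
is a continuous odd function on a circle. Fix $u$ at which it vanishes.

The barycenters of $K^\pm$ have the form $\E X\pm z$, and
\[
\Sigma=\tfrac12(\Sigma_{K^+}+\Sigma_{K^-})+z\otimes z.
\]
By the choice of $u$, for both signs we have
\[
\Tr\bigl(g'(\Sigma)(\Sigma_{K^\pm}-\Sigma)\bigr)=-\langle g'(\Sigma)z,z\rangle.
\]
The matrix $g'(\Sigma)$ is non-negative and preserves $F$, and on $F$ it equals $(M-1)\Sigma^{-1}$. By the Cauchy--Schwarz inequality,
\[
\langle g'(\Sigma)z,z\rangle\geq(M-1)\langle\Sigma^{-1}P_Fz,P_Fz\rangle\geq(M-1)\frac{\langle z,u\rangle^2}{\langle\Sigma u,u\rangle}.
\]
Finally, $\langle z,u\rangle=\E|\langle u,X\rangle-a_u|\geq\frac14\langle\Sigma u,u\rangle^{1/2}$ by (\ref{eq:L1L2}). So $\langle g'(\Sigma)z,z\rangle\geq(M-1)/16=C_0+1$, and (\ref{eq:step}) proves the lemma.
\end{proof}

\begin{lem}\label{lem:slice}
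If $\sigma_2(K)^2<M$, then parallel hyperplanes cut $K$ into two outer parts, each of measure $m(K)/4$, and at most $4\sigma_1(K)+1$ inner parts, each with $\sigma_1\leq C$.
\end{lem}

\begin{proof}
Let $X$ have law $m_K$, and assume without loss of generality that $\E X=0$. Let $u$ be a top unit eigenvector of $\Sigma_K$, and put $W:=\langle u,X\rangle$. The outer parts are those where $W$ is below its first quartile or above its third. By Chebyshev's inequality, the interval between the quartiles has length at most $4\sigma_1(K)$. Divide it into at most $4\sigma_1(K)+1$ intervals $J$ of length at most $1$. These define the inner parts.

Let $w\perp u$ be a unit vector and put $W':=\langle w,X\rangle$. Then $W$ and $W'$ are uncorrelated, and $\Var W'<M$. After both are normalized to have variance one, their joint density is at most $Ce^{-c|x|}$, while the density of the first is at least $c$ between its quartiles. Hence $\E[W'^2\mid W\in J]\lesssim M$. Since also $\Var(W\mid W\in J)\leq1$, each inner part has variance at most $C$ in every direction.
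\end{proof}

\subsection{Proof of Theorem \ref{thm:partition}}
By scaling we may assume $r=1$. We start with the single \textit{active} cell $\R^n$ and perform $D$ rounds of the following procedure.

First, as long as some active cell satisfies $\sigma_2^2\geq M$, we replace it by its two halves from Lemma \ref{lem:bisect}. This stops, because $\Psi\geq0$. Then we apply Lemma \ref{lem:slice} to every active cell. The outer parts remain active, and the inner parts are set aside as final cells.

Each round halves the total measure of the active cells. After $D$ rounds this measure is $2^{-D}$, and every other cell has $\sigma_1\leq C$.

It remains to count. The cells that are active at some time form a binary tree. Put $\Psi_0:=\Psi(\R^n)$ and $S:=\sqrt{\Psi_0}+C_1D$, and follow one branch of the tree. It passes to an outer part $D$ times, and all its other steps are bisections. By (\ref{eq:growth}) and Lemma \ref{lem:bisect}, we have $\Psi\leq S^2$ along the whole branch. Consequently each passage to an outer part increases $\Psi$ by at most $2C_1S$. Each bisection decreases $\Psi$ by at least $1$. So the number of bisections on the branch is at most
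\[
\Psi_0+2C_1SD\leq3S^2.
\]
The tree therefore has depth at most $4S^2$, and it has at most $2^{4S^2+1}$ vertices.

By (\ref{eq:g}), every vertex $K$ satisfies $\sigma_1(K)^2\leq Me^{S^2}$, so it produces at most $e^{CS^2}$ inner parts. The total number of cells is thus at most $e^{CS^2}$. Since $\Psi_0\leq2M\sum_j\log_+\sigma_j(m)$ by (\ref{eq:g}), the proof is complete. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Two-sided bounds for Poincar\'e constants}\label{sec:bounds}

In this section $m$ is a log-concave probability measure on $\R^n$, and $X$ has law $m$. We translate $m$ so that $\E X=0$.

\subsection{Small sets}
We first show that very small sets are not bottlenecks at the scale $\beta_k$.

\begin{lem}\label{lem:small}
Assume $\beta_k(m)\leq1$. Let $A$ be a Borel set such that $v:=\min\{m(A),1-m(A)\}\leq e^{-2k}$. Then $m^+(A)\geq cv$.
\end{lem}

\begin{proof}
We may assume $v>0$. Take $h$ and $m=\int m_\alpha\,d\pi$ from Theorem \ref{thm:needle}.

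Let $P$ be the projection onto the span of the top $\min\{k-1,n\}$ eigenvectors of the covariance matrix. The unit sphere of this span has a $\frac12$-net $\mathcal N$ with at most $5^k$ points, and $|PX|\leq2\max_{u\in\mathcal N}|\langle u,X\rangle|$. Hence $\|\,|PX|\,\|_k\leq10k\,\omega_k(m)\leq10k$.

The vector $(I-P)X$ is log-concave on its range, and its covariance is at most $I$ because $\sigma_k(m)\leq1$. We apply (\ref{eq:KLS3}) to this vector and use $|h(X)-h((I-P)X)|\leq|PX|$. After adding a constant to $h$, we obtain $\|h(X)\|_k\leq Ck$. By Markov's inequality there is $R\leq Ck$ with $m(|h|>R)\leq e^{-3k}$. Therefore the indices $\alpha$ satisfying
\begin{equation}\label{eq:goodneedle}
m_\alpha(|h|>R)\leq e^{-2k}
\end{equation}
have $\pi$-measure at least $1/2$.

Fix such an $\alpha$. Identify $m_\alpha$ with a measure on $\R$ by means of $h$, and put $G(t):=m_\alpha((t,\infty))$. Let $t$ satisfy $G(t)=v$, and put $t':=\min\{t,R\}$. By (\ref{eq:goodneedle}), we have $G(-R)\geq1/2$ and $G(t')\leq e^{-2k}$. Since $-\log G$ is convex,
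\[
-\frac{G'(t)}{G(t)}\geq\frac{\log G(-R)-\log G(t')}{t'+R}\geq\frac{2k-\log2}{2R}\geq c.
\]
So the density of $m_\alpha$ at $t$ is at least $cv$. The same holds at the point that cuts off a left tail of measure $v$. Half-lines minimize boundary measure and $m_\alpha(A)=m(A)$, so $m_\alpha^+(A)\geq cv$. Now (\ref{eq:fatou}) proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cheeger}]
By scaling we may assume $\beta_k(m)=1$. Then $\sigma_j(m)\leq1$ for $j\geq k$, and $\sigma_1(m)\leq4k\,\omega_k(m)\leq4k$ by (\ref{eq:L1L2}). Hence $\sum_j\log_+\sigma_j(m)\leq k\log(4k)$.

Apply Theorem \ref{thm:partition} with $r=1$ and $D=5k$. We obtain a convex partition $\mathcal P$ with at most $e^{Ck^2}$ cells. The union $\Omega$ of the cells with $\sigma_1>C$ satisfies $m(\Omega)\leq2^{-5k}\leq e^{-3k}$.

Let $A$ be a Borel set. We apply (\ref{eq:KLS2}) to $m_K$ for each cell $K$ outside $\Omega$, and then use (\ref{eq:fatou}). This shows that these cells contribute at most $Cm^+(A)$ to the sum in (\ref{eq:cheeger}).

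The cells in $\Omega$ contribute at most $\min\{v,m(\Omega)\}$, where $v:=\min\{m(A),1-m(A)\}$. If $v\leq e^{-2k}$, then $v\lesssim m^+(A)$ by Lemma \ref{lem:small}. If $v>e^{-2k}$, then (\ref{eq:KLS2}) for $m$ gives
\[
m(\Omega)\leq e^{-3k}\leq\frac vk\lesssim m^+(A).
\]
In both cases (\ref{eq:cheeger}) follows.
\end{proof}

\subsection{Upper bounds}
The upper bound in Theorem \ref{thm:explicit} is already attained on a marginal of dimension at most $k$.

\begin{prop}\label{prop:upper}
There is a subspace $E$ with $\dim E\leq k$ such that $\hnu_{k,p}(m_E)^{1/p}\lesssim1/\beta_k(m)$ for all $p\in[1,\infty)$.
\end{prop}

\begin{proof}
Suppose first that $\beta_k=\sigma_k$. Let $E$ be spanned by the top $k$ eigenvectors of the covariance matrix, and consider the affine functions $\phi(x)=a+\langle w,x\rangle$ with $w\in E$. They form a space of dimension $k+1$, and $\|\phi\|_p\geq\|\phi\|_1\geq\sigma_k|w|/4$ by (\ref{eq:L1L2}). This settles the first case.

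Suppose next that $\beta_k=\omega_k$. Let $u$ attain the supremum defining $\omega_k$, and put $E:=\R u$. Let $\rho$ be the density of $W:=\langle u,X\rangle$, and define
\[
R:=\sup\{|t|\mid\rho(t)\geq e^{-k}\rho(0)\}.
\]
Replacing $u$ by $-u$ if necessary, we may assume that the supremum is approached from the positive side. By log-concavity, $\rho(t)\geq\rho(0)e^{-kt/R}$ for $0\leq t<R$, and $\rho(t)\leq\rho(0)e^{-k|t|/R}$ for $|t|>R$. The first inequality gives $\rho(0)R\leq2k$. The second then gives
\[
(k\omega_k)^k=\E|W|^k\leq R^k+2\rho(0)\,k!\,(R/k)^{k+1}\leq5R^k.
\]
Thus $R\geq k\omega_k/5$.

On $[0,R)$ the function $\log(\rho/\rho(0))$ is concave with values in $[-k,1]$, so its total variation is at most $k+2$. Divide $[0,R)$ into $2k+2$ equal intervals, which have length at least $\omega_k/20$. On at least $k+1$ of them, $\log\rho$ oscillates by at most $2$. The tent functions on these intervals have disjoint supports and satisfy $\|\phi'\|_p\lesssim\|\phi\|_p/\omega_k$. Hence every function in their span satisfies the same inequality.
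\end{proof}

\subsection{Proof of Theorem \ref{thm:explicit}}
The first inequality in (\ref{eq:explicit}) follows from Proposition \ref{prop:upper}. For the second, take $\mathcal P$ from Theorem \ref{thm:cheeger}, and let $N_k$ be the integer part of the bound on its number of cells. By (\ref{eq:cheeger}),
\begin{equation}\label{eq:half}
m_K(A)\leq\tfrac12\ \text{ for all }K\in\mathcal P\quad\Longrightarrow\quad m(A)\lesssim\beta_k\,m^+(A).
\end{equation}
Among $N_k+1$ disjoint sets, at least one satisfies the hypothesis of (\ref{eq:half}). Hence $\mathcal I_{N_k}(m)\geq c/\beta_k$.

Let $L$ be an $(N_k+1)$-dimensional space as in (\ref{eq:def}). The support of $m_K$ is convex, so each $\phi\in L$ has a unique median with respect to $m_K$. This median is a continuous odd function of $\phi$. By the Borsuk--Ulam theorem, there is a non-zero $\phi\in L$ whose median vanishes on every cell. Let $\phi_\pm$ be its positive and negative parts. For $t>0$, the sets $\{\phi_\pm^p>t\}$ satisfy the hypothesis of (\ref{eq:half}). Integrating in $t$ and using (\ref{eq:coarea}), we get
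\[
\|\phi\|_p^p\lesssim\beta_k\int p\,|\phi|^{p-1}|\nabla\phi|\,dm\leq p\,\beta_k\,\|\phi\|_p^{p-1}\|\nabla\phi\|_p.
\]
Therefore $\hnu_{N_k,p}(m)^{1/p}\geq c/(p\beta_k)$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reduction to a marginal}\label{sec:marginal}

Theorem \ref{thm:cheeger} approximates a function of small energy by a function that is constant on the cells, and such a function depends on boundedly many linear coordinates. To prove Theorem \ref{thm:marginal} we must also control the gradient of the approximation. For this reason we partition the convolution of $m$ with a Gaussian rather than $m$ itself.

\begin{prop}\label{prop:operator}
Let $m$ be a log-concave probability measure on $\R^n$ with $\beta_k(m)\leq1$. There are a subspace $E$ with $\dim E\leq e^{Ck^2}$ and a linear operator $T$ with the following properties. For every Lipschitz function $\phi$, the function $T\phi$ is Lipschitz and depends only on $P_Ex$. For every $p\in(1,\infty)$,
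\begin{align}
\|\nabla T\phi\|_p&\leq a_p\|\phi\|_p,\label{eq:T1}\\
\|T\phi-\phi\|_p^p&\leq C\,p\,2^p\,\|\phi\|_p^{p-1}\|\nabla\phi\|_p,\label{eq:T2}
\end{align}
where $a_p$ is the $L^{p/(p-1)}$-norm of a standard Gaussian variable.
\end{prop}

\begin{proof}
Let $X$ have law $m$, let $Z$ be an independent standard Gaussian vector, and let $m'$ be the law of $Y:=X+Z$. Then $m'$ is log-concave and $\beta_k(m')\leq2$. Take a partition $\mathcal P$ for $m'$ from Theorem \ref{thm:cheeger}, and let $E$ be the span of the normals of its cutting hyperplanes. Each cut adds one cell, so $\dim E\leq e^{Ck^2}$. The cell containing a point $y$ is determined by $P_Ey$.

For $y\in K\in\mathcal P$ put $\overline\phi(y):=\E[\phi(X)\mid Y\in K]$, and define
\[
T\phi(x):=\E\,\overline\phi(x+Z).
\]
This is a smooth Lipschitz function of $P_Ex$. For a unit vector $u$,
\[
\langle u,\nabla T\phi(x)\rangle=\E\bigl[\overline\phi(x+Z)\langle u,Z\rangle\bigr]\leq a_p\bigl(\E|\overline\phi(x+Z)|^p\bigr)^{1/p}.
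\]
Since $\|\overline\phi(Y)\|_p\leq\|\phi\|_p$, this proves (\ref{eq:T1}).

Given $(X,Y)$ with $Y\in K$, let $X'$ be drawn from the law of $X$ conditioned on $Y\in K$. Then $T\phi(X)=\E[\phi(X')\mid X]$. We claim that every Borel set $A$ satisfies
\begin{equation}\label{eq:claim}
\Prob\bigl(1_A(X)\neq1_A(X')\bigr)\lesssim m^+(A).
\end{equation}

Let $m^y$ be the law of $X$ given $Y=y$. It is proportional to $e^{-|x-y|^2/2}dm(x)$, so it is log-concave with covariance at most $I$. Put $q(y):=m^y(A)$. By (\ref{eq:KLS2}) and (\ref{eq:fatou}),
\[
\delta:=\int q(1-q)\,dm'\lesssim m^+(A).
\]
The vector $\nabla q(y)$ is the covariance of $1_A$ and $x$ under $m^y$, so $|\nabla q|\leq1$. Applying (\ref{eq:coarea}) to the truncation of $q$ at the levels $1/3$ and $2/3$, we get
\[
\int_{1/3}^{2/3}(m')^+(\{q>t\})\,dt\leq m'\bigl(\tfrac13\leq q\leq\tfrac23\bigr)\leq\tfrac92\,\delta.
\]
Choose $t\in(1/3,2/3)$ such that $A':=\{q>t\}$ satisfies $(m')^+(A')\lesssim\delta$. Then
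\[
\Prob\bigl(1_A(X)\neq1_{A'}(Y)\bigr)=\int_{A'}(1-q)\,dm'+\int_{\R^n\setminus A'}q\,dm'\leq3\delta.
\]
Let $B$ be the union of the cells in which $A'$ has more than half of the $m'$-measure. By (\ref{eq:cheeger}), $m'(A'\triangle B)\lesssim\delta$, and hence $\Prob(1_A(X)\neq1_B(Y))\lesssim\delta$. Since $B$ is a union of cells, the pairs $(X,1_B(Y))$ and $(X',1_B(Y))$ have the same law. The claim (\ref{eq:claim}) follows from the triangle inequality.

We apply (\ref{eq:claim}) to the superlevel sets of $\psi:=|\phi|^p\operatorname{sgn}\phi$ and integrate over the level. By (\ref{eq:coarea}) and H\"older's inequality,
\[
\E|\psi(X)-\psi(X')|\lesssim\int|\nabla\psi|\,dm\leq p\,\|\phi\|_p^{p-1}\|\nabla\phi\|_p.
\]
Finally, Jensen's inequality and an elementary inequality for real numbers give
\[
\|T\phi-\phi\|_p^p\leq\E|\phi(X)-\phi(X')|^p\leq2^{p-1}\,\E|\psi(X)-\psi(X')|.
\]
This proves (\ref{eq:T2}).
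\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:marginal}]
Enlarging $E$ can only decrease $\hnu_{j,p}(m_E)$. So it is enough to find a subspace for each index $j\leq k$ separately and to take their sum. We treat $j=k$.

Let $C_2$ be the constant in (\ref{eq:T2}), and put $\epsilon_p:=(2C_2\,p\,4^p)^{-1}$. The number $\hnu_{k,p}(m)$ is positive by (\ref{eq:KLS2}). After scaling $m$, we may assume $\hnu_{k,p}(m)^{1/p}=\epsilon_p$. It then suffices to find $E$ for which $\hnu_{k,p}(m_E)$ is bounded by a constant depending only on $p$.

If $\beta_k(m)>1$, then Proposition \ref{prop:upper} provides such a subspace, of dimension at most $k$.

If $\beta_k(m)\leq1$, take $E$ and $T$ from Proposition \ref{prop:operator}. Choose a $(k+1)$-dimensional space $L$ of Lipschitz functions on which $\|\nabla\phi\|_p\leq2\epsilon_p\|\phi\|_p$. For $\phi\in L$, (\ref{eq:T2}) gives $\|T\phi-\phi\|_p\leq\frac12\|\phi\|_p$, and therefore $\|T\phi\|_p\geq\frac12\|\phi\|_p$. Thus $T(L)$ is a $(k+1)$-dimensional space of Lipschitz functions on $E$. By (\ref{eq:T1}), we have $\|\nabla T\phi\|_p\leq2a_p\|T\phi\|_p$ for $\phi\in L$. Hence $\hnu_{k,p}(m_E)^{1/p}\leq2a_p$.

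The case $p=2$ is (\ref{eq:marginal}). This completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Sharpness}\label{sec:sharp}

\subsection{On Theorem \ref{thm:explicit}}
Neither of the two terms in $\beta_k$ can be dropped from the lower bound. For the standard Gaussian measure on $\R^n$, we have $\omega_k\leq k^{-1/2}$ and $\lambda_N=1$ for all $N\leq n$, and $n$ is arbitrary. For the measure $e^{-x}dx$ on $(0,\infty)$, we have $\sigma_2=0$ and $\lambda_N=1/4$ for all $N$.

The index $N_k$ must be at least exponential in $k$. Let $m$ be the uniform measure on $[0,1]^n$, and let $k=n+1$. Then $\sigma_k=0$ and $\omega_k\leq\sqrt n/k$, so $\beta_k^{-2}\geq k$. The eigenfunctions $\prod_{i\in J}\cos(\pi x_i)$ with $|J|=j$ show that $\lambda_N\leq\pi^2j$ whenever $N<\binom nj$. Take $j=\lfloor\epsilon n\rfloor$, where $\epsilon>0$ is a small constant. We see that an inequality $\lambda_{N_k}\geq c\beta_k^{-2}$ forces $N_k\geq e^{c'k}$ for large $k$. The same conclusion then holds for the number of cells in Theorem \ref{thm:cheeger}.

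\subsection{On Theorem \ref{thm:marginal}}
Let $m$ be the standard Gaussian measure on $\R^k$, so that $\lambda_k(m)=1$. A marginal of dimension $d$ has $\binom{d+j}{j}\leq(d+1)^j$ eigenvalues not exceeding the integer $j$. Hence $\lambda_k(m_E)\leq j$ forces $\dim E+1\geq k^{1/j}$. So the dimension in Theorem \ref{thm:marginal} has to grow at least like a power of $k$.

\begin{rem}
We do not know whether Theorem \ref{thm:marginal} holds with $\dim E\leq k$, or even with a polynomial bound. Our proof bounds $\dim E$ by the number of cells, which is necessarily exponential. A polynomial bound would therefore require a further idea.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Infinite-dimensional limits}\label{sec:infinite}

\begin{proof}[Proof of Corollary \ref{cor:infinite}]
Apply Theorem \ref{thm:explicit} to each $m_n$ and take the infimum over $n$. We obtain
\[
\lambda_k(m)\lesssim\beta_k(m)^{-2}\lesssim\lambda_{N_k}(m).
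\]
Since $\lambda_k(m)$ is non-decreasing in $k$, the first assertion follows. These inequalities also show that $\lambda_k(m)\to\infty$ if and only if $\beta_k(m)\to0$.

Put $\sigma_k:=\sup_n\sigma_k(m_n)$ and $\omega_k:=\sup_n\omega_k(m_n)$. Suppose that $\omega_k\to0$. Then every $\omega_k$ is finite, since $k\omega_k$ is non-decreasing. The supremum in (\ref{eq:expmoments}) is at most $1+\sum_{k\geq1}(et\omega_k)^k$, which is finite. Conversely, (\ref{eq:expmoments}) implies $\limsup_k\omega_k\leq1/t$ for every $t>0$. Thus $\omega_k\to0$ is equivalent to (\ref{eq:expmoments}). Under this condition the covariance is a bounded operator on $\ell^2$ with min-max values $\sigma_k^2$, so it is compact if and only if $\sigma_k\to0$.
\end{proof}

For Lipschitz functions the moments play no role. The next statement concerns the kind of compactness that arises in Gromov's theory of concentration of spaces \cite{Gr,FSh}. Let $\mathcal L(m)\subset L^1(m)$ be the set of $1$-Lipschitz functions with mean zero.

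\begin{cor}
Let $\mathcal M$ be a family of log-concave probability measures, in arbitrary dimensions, with $s:=\sup_{m\in\mathcal M}\sigma_1(m)<\infty$. The sets $\mathcal L(m)$, $m\in\mathcal M$, are uniformly totally bounded if and only if $\sup_{m\in\mathcal M}\sigma_k(m)\to0$ as $k\to\infty$.
\end{cor}

\begin{proof}
By (\ref{eq:L1L2}), the centered coordinates along the top $k$ principal axes are $k$ elements of $\mathcal L(m)$ at mutual distance at least $\sigma_k(m)/4$. This proves necessity.

For sufficiency, fix $\epsilon>0$. Apply Theorem \ref{thm:partition} with $r=\epsilon$ and with $D$ such that $2^{-D/2}s\leq\epsilon$. The number of cells is bounded uniformly over $\mathcal M$. Given $h\in\mathcal L(m)$, replace it by its mean on each cell with $\sigma_1\leq C\epsilon$, and by $0$ on the other cells. By (\ref{eq:KLS1}) and the Cauchy--Schwarz inequality, this changes $h$ by at most $C\epsilon$ in $L^1(m)$. The resulting functions lie in a ball of radius $Cs$ in a normed space of uniformly bounded dimension. Such a ball has an $\epsilon$-net of uniformly bounded size.
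\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
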